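\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\PG}{\mathrm{PG}}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{On semifield flocks in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q$ be odd and let $L_U$ be an $\F_q$-linear set of rank $n$ of $\PG(2,q^n)$ consisting of internal points of a conic. Such sets correspond to semifield flocks and to commutative semifields of rank two over their middle nucleus. Their known classification requires $q$ to be at least quadratic in $n$. We classify them for $q\geq 10^{18}$ and \emph{every} $n$. In particular, in characteristic $p>10^{18}$ every semifield flock is linear or of Kantor--Knuth type.
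\end{abstract}

\section{Introduction}

Let $q$ be a power of an odd prime $p$, let $V=\F_{q^n}^3$ and let $\Delta(a,b,c)=b^2-4ac$. An $\F_q$-subspace $U$ of $V$ defines the \emph{linear set} $L_U=\{\langle u\rangle_{\F_{q^n}}: u\in U\setminus\{0\}\}$ of $\PG(2,q^n)$, of \emph{rank} $\dim_{\F_q}U$. We call $U$ \emph{internal} if $\Delta(u)$ is a non-square of $\F_{q^n}$ for every non-zero $u\in U$, that is, if all the points of $L_U$ are internal to the conic $\Delta=0$. The coordinates $a$ and $c$ are injective on an internal subspace, so its dimension is at most $n$. The internal subspaces of dimension $n$ are the spaces
\begin{equation}\label{fg}
U=\{(t,g(t),-f(t)) : t\in\F_{q^n}\},
\end{equation}
where $f,g$ are $\F_q$-linear and $g(t)^2+4tf(t)$ is a non-square for all $t\neq0$.

Cohen and Ganley \cite{CG} showed that these pairs $(f,g)$ describe the commutative semifields of order $q^{2n}$ whose middle nucleus contains $\F_{q^n}$ and whose centre contains $\F_q$. The same pairs describe the \emph{semifield flocks} of the quadratic cone $X_0X_1=X_2^2$ of $\PG(3,q^n)$. These are the partitions of the cone minus its vertex by the planes $tX_0-f(t)X_1+g(t)X_2+X_3=0$, with $f,g$ additive. The largest subfield over which $f$ and $g$ are linear is the \emph{kernel} of the flock. Semifield flocks are also equivalent to translation ovoids of $Q(4,q^n)$ \cite{Lu97,Thas}.

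For a non-square $m$ and $s\in\Z_n$, the subspace
\[U_{m,s}=\{(x,0,-mx^{q^s}) : x\in\F_{q^n}\}\]
is internal. For $s=0$ it gives the linear flock, the field and the elliptic quadric. For $s\ne0$ it gives the Kantor--Knuth flocks, the Dickson semifields and the Kantor ovoids. The other known examples are the family of Cohen and Ganley and a sporadic example over $\F_{3^5}$ \cite{BLP,PW}, and they all have characteristic $3$. In characteristic $2$ only the field occurs \cite{CG}. In odd characteristic the classification has been an open problem since \cite{CG}.

In \cite{BLB}, Blokhuis, Lavrauw and Ball prove that the spaces $U_{m,s}$ are the only examples when $q\geq 4n^2-8n+2$. For $q$ prime, the bound is lowered in \cite{La} to $q>2n^2-(4-2\sqrt3)n+3-2\sqrt3$. The case $n=4$ is completed by computer in \cite{LR}. The two bounds come from estimates on the sublines of $L_U$, and for a fixed $q$ they cover only $n=O(\sqrt q)$. To our knowledge, the classification was not known in any single odd characteristic.

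We remove the dependence on $n$. We prove the following two theorems.

\begin{theorem}\label{main1}
Let $q\geq10^{18}$ be odd and let $n\geq1$. Every internal $\F_q$-subspace of $V$ of dimension at least $0.99n$ is mapped into some $U_{m,s}$ by an isometry of $\Delta$.
\end{theorem}

\begin{theorem}\label{main2}
Let $q\geq10^{18}$ be odd and let $n\geq1$.
\begin{enumerate}
\item A semifield flock of the quadratic cone of $\PG(3,q^n)$ whose kernel contains $\F_q$ is linear or of Kantor--Knuth type.
\item A commutative semifield of order $q^{2n}$ whose middle nucleus contains $\F_{q^n}$ and whose centre contains $\F_q$ is isotopic to a field or to a Dickson semifield.
\end{enumerate}
In particular, let $p>10^{18}$ be a prime. Then these conclusions hold for all semifield flocks, and all commutative semifields of rank two over the middle nucleus, in characteristic $p$. Moreover, every translation ovoid of $Q(4,p^h)$ is an elliptic quadric or a Kantor ovoid.
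\end{theorem}

We have not tried to optimize the constant. For smaller $q$ we add nothing to the results quoted above.

We adopt the setting used by Pepe \cite{Pepe} for subspaces defining the same linear set. There, the conjugates of the coordinates become independent variables in the cyclic representation of \cite{Lu99}. Here the cyclic representation splits the norm of $\Delta$ into $n$ quadrics. We show that either its character sum on $U$ is small, or these quadrics pair off on a subspace of small codimension. The cyclic shifts then make the pairing rational. This resembles a step in \cite{Pepe}, where a low-rank block of a Dickson matrix is compared with its cyclic shifts to recover a structure defined over $\F_q$.

Combining a vanishing theorem with Betti number bounds, to get estimates for fixed $q$ and growing $n$, is a strategy used over function fields by Sawin \cite{Sawin}. Our Betti bound uses the hyperplane sections of Katz \cite{Katz01} and a degeneration in the spirit of \cite{WZ}. Our vanishing theorem iterates the mechanism behind the non-resonance theorems for hyperplane arrangements \cite{CDO}.

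Section 2 contains the cyclic representation and the estimate for character sums. In Section 3 we study the restrictions of the $n$ quadrics to subspaces of small codimension. The main results are proved in Section 4.

\section{The geometric and cohomological setting}

Let $K$ be the algebraic closure of $\F_q$. We embed $V$ in $(K^3)^n$ by $u\mapsto(u,u^q,\ldots,u^{q^{n-1}})$. For an $\F_q$-subspace $X$ of $V$, the $K$-span $X_K$ of its image is isomorphic to $X\otimes_{\F_q}K$. The semilinear map
\[\sigma:(v_0,\ldots,v_{n-1})\mapsto(v_{n-1}^q,v_0^q,\ldots,v_{n-2}^q)\]
is the Frobenius map of $X_K$. Hence the $\sigma$-stable $K$-subspaces of $X_K$ are the spaces $X'_K$, with $X'$ an $\F_q$-subspace of $X$.

For $i\in\Z_n$, let $\pi_i:X_K\to K^3$ be the $i$-th projection and let $\Delta_i=\Delta\circ\pi_i$. Each $\pi_i$ has rank $e(X):=\dim_{\F_{q^n}}\langle X\rangle_{\F_{q^n}}$. The product $\prod_i\Delta_i$ is defined over $\F_q$, and its value at $u\in X$ is $N_{q^n|q}(\Delta(u))$. Let $\chi$ be the quadratic character of $\F_q$. If $X$ is internal of dimension $d$, then
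\begin{equation}\label{full}
\sum_{u\in X}\chi\Big(\prod_i\Delta_i(u)\Big)=-(q^d-1).
\end{equation}

Cohomology is taken over $K$, with coefficients in $\overline{\mathbb Q}_\ell$, $\ell\ne p$. For a non-zero polynomial $P$ on an affine space, $M(P)$ is the open set $P\neq0$ and $\cL(P)$ is the quadratic Kummer sheaf of $P$ on $M(P)$. It is lisse of rank one and self-dual. We write $H^j(P)=H^j(M(P),\cL(P))$. Besides the K\"unneth formula, base change and Poincar\'e duality, we will need the following facts.

\begin{enumerate}
\item[(E1)] (Artin) A constructible sheaf on an affine variety of dimension $d$ has $H^j=0$ for $j>d$. A lisse sheaf on a smooth affine variety of pure dimension $d$ has $H^j_c=0$ for $j<d$.
\item[(E2)] (Trace formula and \cite{De}) If $P$ is defined over $\F_q$, then
\[\Big|\sum_{u\in\F_q^d}\chi(P(u))\Big|\leq\sum_j q^{d-j/2}\dim H^j(P).\]
\item[(E3)] (\cite[Cor.\ 3.4.1]{Katz93}) If $d\geq2$ and $Y$ is a general affine hyperplane of $\A^d$, the restriction $H^j(P)\to H^j(P|_Y)$ is injective for $j\leq d-1$.
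\item[(E4)] (\cite[\S4]{BBD}) Perverse sheaves have finite length. A simple one is the intermediate extension of a shifted lisse sheaf on a smooth dense open subset of its irreducible support. A perverse sheaf whose support has dimension $z$ has $\cH^k=0$ for $k<-z$. If $\iota$ is the inclusion of the complement of a hypersurface, then $\iota_!$ and $R\iota_*$ preserve perversity. Pull-back by a surjective linear map, shifted by the dimension of the kernel, is exact on perverse sheaves and preserves simplicity.
\item[(E5)] (\cite{Sp}) If a complex $G$ on $\A^d$ is equivariant under scalar multiplication, then $H^k(\A^d,G)$ is the stalk $\cH^k(G)_0$ at the origin.
\end{enumerate}

\begin{lemma}\label{betti}
Let $d\leq n$ and let $P=P_1\cdots P_n$ be a non-zero polynomial on $\A^d$, with $\deg P_i\leq2$. Then $\dim H^j(P)\leq(17n/j)^j$ for all $j\geq1$.
\end{lemma}
\begin{proof}
By (E1) and (E3) we may assume that $d=j$. By duality, we have to bound $\dim H_c^j(M(P),\cL(P))$.

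Suppose first that the $P_i$ are general. Then the quadrics $P_i=0$ and the hyperplane at infinity form a divisor with simple normal crossings in $\mathbb P^j$. Let $Y$ be the affine complement in $\mathbb P^j$ of the first quadric, and let $\iota:M(P)\to Y$ be the inclusion. The sheaf $\cL(P)$ has monodromy $-1$ around that quadric, so $H^i_c(M(P),\cL(P))=H^i(Y,\iota_!\cL(P))$. By (E1), this group vanishes for $i\ne j$.

Since $\cL(P)$ is tame of rank one, its Euler characteristic is that of $M(P)$. This is the top Chern number of the logarithmic tangent bundle, that is, the coefficient of $h^j$ in $(1+h)^j(1+2h)^{-n}$. As $j\leq n$, its absolute value is at most the coefficient of $h^j$ in $(1-2h)^{-2n}$, which is
\[2^j\binom{2n+j-1}{j}\leq 2^j\binom{3n}{j}\leq\Big(\frac{17n}{j}\Big)^j.\]

For arbitrary $P_i$, choose general $P_i'$ and put $\widetilde P=\prod_i((1-t)P_i+tP_i')$ on $\A^1\times\A^j$. Let $\pi:M(\widetilde P)\to\A^1$ be the projection and let $\mathcal F=R^j\pi_!\cL(\widetilde P)$. By (E1), $R^i\pi_!\cL(\widetilde P)=0$ for $i<j$. Hence
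\[H^0_c(\A^1,\mathcal F)=H^j_c(M(\widetilde P),\cL(\widetilde P))=0,\]
because $M(\widetilde P)$ is smooth and affine of dimension $j+1$. So $\mathcal F$ has no section supported at a point, and the dimension of its stalk at $t=0$ is at most its generic rank.
\end{proof}

From now on we put
\[\delta=\frac1{20000},\qquad\tau=\frac{\delta n}{360}.\]

\begin{corollary}\label{sum}
Let $q\geq10^{18}$ and let $P$ be as in Lemma \ref{betti}, with $P$ defined over $\F_q$ and the $P_i$ over $K$. If $H^j(P)=0$ for all $j<\tau$, then $\big|\sum_{u\in\F_q^d}\chi(P(u))\big|\leq q^d/7$.
\end{corollary}
\begin{proof}
For $j\geq\tau$ we have $17n/(j\sqrt q)\leq17\cdot7.2\cdot10^6/10^9<1/8$. By (E2) and Lemma \ref{betti}, the sum is at most $q^d\sum_{j\geq1}8^{-j}$ in absolute value.
\end{proof}

\section{Conjugate quadrics with proportional restrictions}

We begin with a Harder--Narasimhan type argument, which produces subspaces defined over $\F_q$.

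\begin{lemma}\label{HN}
Let $\rho_1,\ldots,\rho_N$ be linear maps on $X_K$ of rank at most $r$, whose list of kernels is permuted by $\sigma$, and let $\Lambda>0$. Then $X$ has an $\F_q$-subspace $X'$ of codimension at most $Nr/\Lambda$ with the following property. If $W$ is a subspace of codimension $w$ of $X'_K$, then $\rho_i(W)\neq\rho_i(X'_K)$ for at most $\Lambda w$ indices $i$.
\end{lemma}
\begin{proof}
For a subspace $W$ of $X_K$, put $h(W)=\sum_i\dim\rho_i(W)-\Lambda\dim W$. We have $h(W+W')+h(W\cap W')\leq h(W)+h(W')$, so there is a unique largest subspace minimizing $h$. Since $h(\sigma W)=h(W)$, this subspace is $\sigma$-stable, and so it is of the form $X'_K$. The inequality $h(X'_K)\leq h(X_K)$ bounds the codimension, and $h(X'_K)\leq h(W)$ gives the last assertion.
\end{proof}

\begin{definition}
A subspace $X$ is \emph{balanced} if, for every subspace $W$ of $X_K$, we have $\pi_i(W)\neq\pi_i(X_K)$ for at most $60\codim W$ indices $i$.
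\end{definition}

In the rest of this section, $X$ is internal and balanced, of dimension $d$ and with $e(X)\geq2$. We put $A=X_K$ and $P=\prod_i\Delta_i$. On a tangent line of the conic, $\Delta$ takes only square values. Hence $\Delta$ is non-degenerate on $\langle X\rangle_{\F_{q^n}}$. Up to isometry, one of the following occurs, and in each case we define a labelled family $\Omega$ of \emph{factors}.
\begin{enumerate}
\item[(I)] $e(X)=3$. The factors are the $n$ quadrics $\Delta_i$, of rank $3$.
\item[(II)] $X$ spans the secant line $b=0$, on which $\Delta=-4ac$. The factors are the $2n$ linear forms on $A$ extending $a^{q^i}$ and $c^{q^i}$, $i\in\Z_n$.
\item[(III)] $X$ spans an external line, on which $\Delta=z^{1+q^n}$ for an $\F_{q^n}$-linear bijection $z$ onto $\F_{q^{2n}}$. The factors are the $2n$ linear forms on $A$ extending $z^{q^i}$, $i\in\Z_{2n}$.
\end{enumerate}
Each factor belongs to one $\Delta_i$, and $P$ is the product of all the factors up to a constant. Factors with different labels are regarded as distinct, even when they are proportional. The map $\sigma$ permutes $\Omega$ by the rule $(\sigma f)(\sigma x)=f(x)^q$, and $\sigma^{2n}$ acts trivially on $\Omega$.

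For $f\in\Omega$, let $N_f$ be the radical of $f$ in case (I) and its kernel in cases (II) and (III). Then
\begin{equation}\label{kernels}
\bigcap_{f\in\Omega}N_f=0,\qquad\sum_{f\in\Omega}\codim N_f\leq3n.
\end{equation}

\begin{definition}
Let $W$ be a subspace of $A$. A factor $f$ is \emph{full} on $W$ if $W+N_f=A$. Two distinct factors $f,g$ are \emph{partners} on $W$ if $g|_W=\lambda f|_W$ for some $\lambda\in K^*$. A factor is \emph{isolated} on $W$ if it is full on $W$ and has no partner on $W$.
\end{definition}

\begin{theorem}\label{vanishing}
Suppose that on every subspace of $A$ of codimension at most $\delta n$ some factor is isolated. Then $H^j(P)=0$ for all $j<\tau$.
\end{theorem}
\begin{proof}
For $I\subseteq\Z_n$, let $W_I=\bigcap_{i\in I}\ker\pi_i$ and let $p_I:A\to A/W_I$ be the projection. Put $P^I=\prod_{i\notin I}\Delta_i$ and $O_I=M(P^I)$. We call a perverse sheaf $G$ on $A$ \emph{admissible} if, for every $I$, each composition factor of $G|_{O_I}$ has the form
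\begin{equation}\label{adm}
\cL(P^I)\otimes\big(p_I^*G_0[\dim W_I]\big)\big|_{O_I},
\end{equation}
with $G_0$ a simple perverse sheaf on $A/W_I$. Subquotients of admissible sheaves are admissible. By (E4), we also have the following two properties.

(a) If $\iota:M(P)\to A$ is the inclusion, then $R\iota_*\cL(P)[d]$ is admissible. Indeed, $\prod_{i\in I}\Delta_i$ is a function on $A/W_I$. So on $O_I$ this sheaf is $\cL(P^I)$ tensored with the shifted pull-back of a perverse sheaf on $A/W_I$.

(b) Let $G$ be simple and admissible, let $f$ be a factor belonging to $\Delta_i$, and let $\iota_f:M(f)\to A$ be the inclusion. Then $\iota_{f!}\iota_f^*G$ is admissible. Indeed, if $i\notin I$, it agrees with $G$ on $O_I$. If $i\in I$, then $f$ is a function on $A/W_I$, and we may apply the same operation to $G_0$ in \eqref{adm}.

\medskip
We claim that, if $G$ is simple and admissible and its support $Z$ has codimension $\kappa$ in $A$, then
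\begin{equation}\label{claim}
\cH^k(G)_0=0\qquad\text{for all } k<-d+\tau+\kappa/2.
\end{equation}
We use descending induction on $\kappa$. If $\kappa\geq2\tau$, then $-d+\tau+\kappa/2\leq-\dim Z$, and \eqref{claim} follows from (E4).

Let $\kappa<2\tau$ and let $I$ be the set of indices $i$ such that $\Delta_i$ vanishes on $Z$. Let $T$ be the tangent space of $Z$ at a smooth point. If $\pi_i(T)=\pi_i(A)$, then $\pi_i(Z)$ is dense in $\pi_i(A)$, so $i\notin I$. As $X$ is balanced, we get $|I|\leq60\kappa$. Hence $W:=W_I$ has codimension at most $180\kappa<\delta n$, and some factor $f$ is isolated on $W$. Since $f$ is not constant on $W$, it belongs to a $\Delta_i$ with $i\notin I$.

The variety $Z$ meets $O_I$, so $G|_{O_I}$ has the form \eqref{adm} and $Z=p_I^{-1}(Z_0)$, where $Z_0$ is the support of $G_0$. As $f$ is full on $W$, we can identify $A/W$ with a complement of $W$ contained in $N_f$. Then $Z=Z_0\times W$, and $f$ depends only on the second component. The polynomial $f|_W$ is a non-zero linear form or a quadric of rank $3$, so it is irreducible. Therefore
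\[D:=Z\cap\{f=0\}=Z_0\times\{f|_W=0\}\]
is an irreducible divisor of $Z$. Its generic point $\xi$ lies over the generic point of $Z_0$. So near $\xi$ the variety $Z$ is smooth, $p_I^*G_0$ is a shifted lisse sheaf on $Z$, and $f$ is a local equation of $D$.

Suppose that another factor $g$ of $P^I$ vanishes on $D$. For each $z\in Z_0$, the polynomial $w\mapsto g(z+w)$ is then divisible by $f(w)$. As $\deg g=\deg f$, we get $g(z+w)=\lambda(z)f(w)$. The terms of top degree give $g|_W=\lambda(z)f|_W$. Since $g$ does not vanish on $Z$, we have $\lambda(z)\ne0$ for some $z$. So $g$ is a partner of $f$ on $W$, a contradiction.

Hence $P^I$ vanishes to order exactly one along $D$. By \eqref{adm}, the lisse sheaf defining $G$ has monodromy $-1$ around $D$, so its intermediate extension $G$ has zero stalk at $\xi$. Since $G$ is simple and $f$ does not vanish on $Z$, there is an exact sequence of perverse sheaves
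\[0\to G'\to\iota_{f!}\iota_f^*G\to G\to0 .\]
The sheaf $G'$ is supported on $D$ and has zero stalk at $\xi$. By (b), its composition factors are admissible, and their supports have codimension at least $\kappa+2$. By induction,
\[\cH^{k+1}(G')_0=0\qquad\text{for } k+1<-d+\tau+(\kappa+2)/2.\]
As $f(0)=0$, the middle term of the sequence has zero stalk at the origin. So $\cH^k(G)_0\cong\cH^{k+1}(G')_0$, and \eqref{claim} follows.

\medskip
By (a) and \eqref{claim}, we have $\cH^j(R\iota_*\cL(P))_0=0$ for $j<\tau$. Since $P$ is homogeneous of even degree, $\cL(P)$ is equivariant under scalar multiplication. By (E5), this stalk is $H^j(P)$.
\end{proof}

When the hypothesis of Theorem \ref{vanishing} fails, the subspace on which it fails need not be defined over $\F_q$. We repair this by comparing it with its shifts.

\begin{proposition}\label{pairing}
Let $d\geq0.94n$, and suppose that no factor is isolated on a subspace $W$ of $A$ of codimension at most $\delta n$. Then $X$ has an $\F_q$-subspace $X'$ of codimension at most $0.016n$ such that $e(X')=e(X)$ and two factors are partners on $X'_K$.
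\end{proposition}
\begin{proof}
As $X$ is balanced, the proportion of factors that are not full on $W$ is at most $60\delta=0.003$. For every factor $f$ that is full on $W$, choose a partner $f^*$. The restrictions of $f$ and $f^*$ to $W$ are proportional and of maximal rank, so $N_f\cap W=N_{f^*}\cap W$.

We first show that there are factors $f,g$ such that $\sigma^tf$ and $\sigma^tg$ are partners on $W$ for at least $n/25$ values of $t\in\{0,\ldots,2n-1\}$. Suppose not. Choose $t_1,t_2,t_3$ independently and uniformly in this range, and put $W'=\bigcap_k\sigma^{-t_k}W$. For $f\in\Omega$, put $f_k=\sigma^{-t_k}\big((\sigma^{t_k}f)^*\big)$ whenever this is defined. Then $f_k\neq f$ and $N_{f_k}\cap W'=N_f\cap W'$.

By our assumption, $f_k$ takes any given value with probability less than $1/50$. So the expected proportion of factors $f$ for which $f_1,f_2,f_3$ are not all defined and distinct is at most $3\cdot0.003+3/50=0.069$. Fix $t_1,t_2,t_3$ for which this bound holds, and partition $\Omega$ according to the subspace $N_f\cap W'$. At least $0.931|\Omega|$ factors lie in classes of size at least $4$, so there are at most $0.302|\Omega|$ classes. All the $N_f$ have the same codimension, so \eqref{kernels} gives $\dim W'\leq0.906n$. But $\dim W'\geq0.94n-3\delta n$, a contradiction.

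Let $f,g$ be as above. We apply Lemma \ref{HN}, with $\Lambda=750$, to the $2n$ projections
\[\rho_t:A\to A/(N_{\sigma^tf}\cap N_{\sigma^tg}),\]
which have rank at most $6$. We get a subspace $X'$ of codimension at most $12n/750=0.016n$. As $X$ is balanced and $60\cdot0.016n<n$, we have $\pi_i(X'_K)=\pi_i(A)$ for some $i$. Hence $e(X')=e(X)$.

The subspace $W\cap X'_K$ has codimension at most $\delta n$ in $X'_K$, and $750\delta n<n/25$. So there is a $t$ such that $\sigma^tf$ and $\sigma^tg$ are partners on $W$ and $\rho_t(W\cap X'_K)=\rho_t(X'_K)$. For some $\lambda\neq0$, the polynomial $\sigma^tg-\lambda\sigma^tf$ vanishes on $W$. It factors through $\rho_t$, so it vanishes on $X'_K$.
\end{proof}

\section{Proof of the main results}

In this section $q\geq10^{18}$. We first find a large part of $U$ inside some $U_{m,s}$.

\begin{proposition}\label{large}
Let $U$ be internal of dimension at least $0.99n$. Up to isometry, $U$ contains $\{(x,0,-mx^{q^s}):x\in H\}$, where $m$ is a non-square, $s\in\Z_n$ and $H$ is an $\F_q$-subspace of $\F_{q^n}$ of dimension at least $0.92n$.
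\end{proposition}
\begin{proof}
By Lemma \ref{HN}, applied to the maps $\pi_i$ with $\Lambda=60$, the space $U$ contains a balanced subspace $X$ of dimension at least $0.99n-3n/60=0.94n$. If $e(X)=1$, then by Witt's theorem we may assume that $X\subseteq\langle(1,0,-m)\rangle_{\F_{q^n}}$, and we take $s=0$.

Let $e(X)\geq2$. By \eqref{full} and Corollary \ref{sum}, we have $H^j(\prod_i\Delta_i)\neq0$ for some $j<\tau$. By Theorem \ref{vanishing} and Proposition \ref{pairing}, there is a subspace $X'$ of $X$, with $\dim X'\geq0.92n$ and $e(X')=e(X)$, on which two distinct factors are proportional. We go through the three cases.

In case (I), there are $\lambda\ne0$ and $s\not\equiv0 \pmod n$ such that $\Delta(u)^{q^s}=\lambda\Delta(u)$ for all $u\in X'$. So $\Delta(X')\subseteq\theta\F_{q^k}$, where $k=\gcd(s,n)<n$ and $\theta$ is a value of $\Delta$, hence a non-square. If $n/k\geq3$, then $\theta^{-1}\Delta$ amounts to $k$ quadratic forms over $\F_q$ in more than $2k$ variables. By the Chevalley--Warning theorem it has a non-trivial zero, which is impossible. So $n=2k$, and every element of $\F_{q^k}$ is a square in $\F_{q^n}$. Take a basis $u_1,u_2,u_3$ of $V$ inside $X'$. Its Gram determinant lies in $\theta^3\F_{q^k}$ and equals $-4\det(u_1,u_2,u_3)^2$. Hence $\theta$ is a square, a contradiction.

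In case (III), we have $z^{q^s}=\lambda z$ on $X'$ with $s\not\equiv0\pmod{2n}$. So $z(X')$ lies in a one-dimensional space over $\F_{q^k}$, where $k$ is a proper divisor of $2n$. From $k\geq\dim X'>2n/3$ we get $k=n$. Then $e(X')=1$, a contradiction.

In case (II), two distinct conjugates of $a$ cannot be proportional on $X'$, because $a$ is injective and $\dim X'>n/2$. The same holds for $c$. Therefore $c=-ma^{q^s}$ on $X'$, for some $s$ and some $m\in\F_{q^n}^*$. Since $\Delta=4ma^{1+q^s}$ on $X'$ and $1+q^s$ is even, $m$ is a non-square. We take $H=a(X')$.
\end{proof}

The next result controls the cosets of this subspace.

\begin{proposition}\label{coset}
Let $H$ be an $\F_q$-subspace of $\F_{q^n}$ of dimension $d\geq0.92n$, and let
\[R(x)=(x+\beta)(x^{q^s}+\alpha)+\gamma,\qquad\alpha,\beta,\gamma\in\F_{q^n},\]
where $\gamma$ is zero or a non-square. If $R(x)$ is a non-zero square for all $x\in H$ with at most one exception, then $\gamma=0$ and $\alpha=\beta^{q^s}$.
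\end{proposition}
\begin{proof}
Suppose that the conclusion fails. In the cyclic representation of $\F_{q^n}$, with coordinates $x_i$ on $\A^n$, the norm of $R$ is $P=\prod_iR_i$, where
\[R_i=(x_i+\beta^{q^i})(x_{i+s}+\alpha^{q^i})+\gamma^{q^i}.\]
Let $g_i$ be the product of the $R_j$ involving $x_i$. It is quadratic in $x_i$, and we claim that its discriminant $D_i\in K[x_{i-s},x_{i+s}]$ is non-zero.

If $s=0$, then $D_i=((\alpha-\beta)^2-4\gamma)^{q^i}$. This vanishes only if $\gamma$ is a square, that is, only if $\gamma=0$ and $\alpha=\beta$. If $s\neq0$, then $g_i=R_iR_{i-s}$, and $D_i=0$ only if $R_i$ and $R_{i-s}$ have a common factor involving $x_i$. For $\gamma=0$ this means that $\alpha=\beta^{q^s}$. For $\gamma\neq0$ both polynomials are irreducible, so $R_i=R_{i-s}$. Then $2s\equiv0\pmod n$ and $\gamma^{q^s}=\gamma$, so $\gamma$ lies in $\F_{q^{n/2}}$ and is a square. This proves the claim.

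Choose greedily $E\subseteq\Z_n$, with $|E|\geq n/5$, such that the sets $\{i-s,i,i+s\}$, $i\in E$, are pairwise disjoint. Extend $\cL(P)$ by zero to $\A^n$. For a linear form $l$, let $\cL_\psi(l)$ be its Artin--Schreier sheaf with respect to a fixed non-trivial additive character. We show that, for every $l$,
\begin{equation}\label{twist}
H^j_c(\A^n,\cL(P)\otimes\cL_\psi(l))=0\qquad\text{for }j>2n-|E|.
\end{equation}

Project $\A^n$ onto the coordinates outside $E$. Each $R_j$ involves at most one $x_i$ with $i\in E$. So on a fibre our sheaf is zero or an external product of sheaves on the lines with coordinates $x_i$, $i\in E$. If $D_i\neq0$ at the base point, then $g_i$ has a simple root. In that case the $i$-th sheaf is ramified at that root, and its $H^2_c$ vanishes. Thus, over a point where exactly $k$ of the $D_i$, $i\in E$, vanish, the fibre has no compactly supported cohomology above degree $|E|+k$.

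These $D_i$ are non-zero polynomials in disjoint sets of variables, so such points form a set of dimension at most $n-|E|-k$. As
\[2(n-|E|-k)+|E|+k\leq2n-|E|,\]
the Leray spectral sequence gives \eqref{twist}.

Let $l_1=\cdots=l_r=0$ be the equations of $H_K$ in $\A^n$, where $r=n-d\leq0.08n$. Consider the sheaf $\cL(P)\otimes\cL_\psi(\sum y_kl_k)$ on $\A^n\times\A^r$. Projecting to $\A^n$, we see that its group $H_c^{j+2r}$ is isomorphic to $H^j_c(H_K,\cL(P))$. Projecting to $\A^r$ and using \eqref{twist}, we see that this group vanishes for $j>2n-|E|=2d-(|E|-2r)$.

By duality, $H^j(P|_{H_K})=0$ for all $j<|E|-2r$, and $|E|-2r\geq0.04n>\tau$. Corollary \ref{sum} now gives $\big|\sum_{x\in H}\chi(P(x))\big|\leq q^d/7$. By hypothesis this sum is at least $q^d-2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply the isometry of Proposition \ref{large}, and let $v=(a,b,c)\in U$. For $x\in H$, the vector $v+(x,0,-mx^{q^s})$ lies in $U$, and it is zero for at most one $x$. The value of $\Delta$ at this vector is
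\[4m\Big((x+a)\big(x^{q^s}-\tfrac cm\big)+\tfrac{b^2}{4m}\Big).\]
Since $m$ is a non-square, Proposition \ref{coset} applies with $\beta=a$, $\alpha=-c/m$ and $\gamma=b^2/(4m)$. We get $b=0$ and $c=-ma^{q^s}$, so $v\in U_{m,s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The flock, or the semifield, is given by an internal subspace \eqref{fg} of dimension $n$. By Theorem \ref{main1}, this subspace is isometric to some $U_{m,s}$. Isometric subspaces give equivalent flocks and isotopic semifields (see \cite{BLB,CG}), and (1) and (2) follow. For the last assertions take $q=p$, since additive maps are $\F_p$-linear. The statement on ovoids follows from (1) by the correspondence of \cite{Lu97,Thas}.
\end{proof}

\end{document}
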